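\documentclass[aps,prl,twocolumn,floatfix]{revtex4-1}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{implication}{Implication}

\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\mcL}{\mathcal{L}}
\newcommand{\mcP}{\mathcal{P}}
\newcommand{\mcU}{\mathcal{U}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\tO}{\tilde{\mathrm{O}}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\len}{\mathrm{len}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\ketbra}[2]{|#1\rangle\langle #2|}

\begin{document}
\title{A nearly optimal dissipative Church-Turing theorem on arbitrary interaction graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $N$ subsystems evolving for a time $\tau$ under a local Liouvillian on any interaction graph of bounded degree can be simulated to error $\epsilon$ by a quantum circuit of size $N\tau$ and depth $\tau$, up to factors polylogarithmic in $N\tau/\epsilon$. This size is optimal up to those factors. For dissipative dynamics it was previously known on finite-dimensional lattices. Our bound extends to general $k$-local Liouvillians, where it depends on the interaction strength per site and the size of the input. It gives the same nearly linear cost for long-range models with quadratically many terms. The proof uses no geometry. Many weak rotations are executed at once, at the price of small heralded faults, and the faults are removed by an iteration that doubles the order of the error in each round. The time dependence must be efficiently computable but need not be smooth, and we show that the bound is false without a condition on the time dependence.
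\end{abstract}

\maketitle

According to the strong quantum Church-Turing thesis, the circuit model reproduces physical quantum processes with polynomial overhead. For Markovian open systems, Kliesch, Barthel, Gogolin, Kastoryano, and Eisert turned this into a theorem \cite{KBGKE}. They approximated the evolution under a Liouvillian with $K$ local terms, for time $\tau$ and to error $\epsilon$, by $\OO(K^3\tau^2/\epsilon)$ local channels. The process itself, however, occupies only $N$ subsystems for a time $\tau$. One may therefore ask whether a circuit of size about $N\tau$ and depth about $\tau$ is enough, whatever the pattern of interactions.

Much progress has been made on this question. Algorithms based on block encodings are nearly linear in $\tau$ and polylogarithmic in $1/\epsilon$ \cite{CW,LW}, and their query complexity is now optimal \cite{Query,Kitchen}. For $K$ terms of unit strength they make about $K\tau$ queries. Each query must be able to reach every subsystem, so the gate count is quadratic in $N$ even when $K=\OO(N)$. Product formulas exploit locality, but for open systems the known bounds on the cost of the full channel contain a power of $1/\epsilon$ \cite{CL,Comm,YLCT}. The best of them use local dilations and have overhead $(N\tau/\epsilon)^{1/p}$ at any fixed order $p$ \cite{YLCT}.

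On lattices of fixed dimension, polylogarithmic overhead was obtained for Hamiltonians by Haah, Hastings, Kothari, and Low \cite{HHKL}. It was recently obtained for Liouvillians by Kitchen \cite{Kitchen}, by Trivedi, Yu, and Malz \cite{TYM}, and by Shen, Wu, Yuan, and Zhang \cite{SWYZ}; see also Ref.~\cite{MizL}. These are the results closest to ours. They cut the system into blocks of diameter about $\log(N\tau/\epsilon)$ and pay a polynomial in the volume of a block. On an expander one such block is the whole system, and for power-law interactions the blocks must be polynomially large \cite{Tran}.

Here we remove the geometric assumption. Our results are as follows.

(i) A computable $k$-local Liouvillian of strength $g$ per site can be simulated in depth $1+g\tau$ with $(N+K)(1+g\tau)$ gates, up to polylogarithmic factors.

(ii) On every graph of bounded degree this gives the optimal size $N\tau$, again up to such factors.

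(iii) If the couplings are given by a formula, the dependence on $K$ can disappear, so that the circuit has far fewer gates than the Liouvillian has terms.

(iv) For unrestricted piecewise continuous time dependence, no bound polylogarithmic in $1/\epsilon$ is possible.

For closed systems, where steps backward in time are allowed, product formulas and their refinements already give small overheads on general graphs \cite{CSTWZ,MizM,Comp,MDK}, and faster Trotter steps are known for power laws \cite{LSTT}. We claim no priority for the special case of sparse Hamiltonians.

\paragraph{Setting.}
We consider $N$ sites of dimension $d$ and the master equation $\dot\rho=\mcL_t(\rho)$ with propagator $T_\mcL(t,s)$. The Liouvillian $\mcL=\sum_\Lambda\mcL_\Lambda$ has $K\le N^k$ terms, each acting on a set $\Lambda$ of at most $k$ sites:
\begin{equation}
\mcL_\Lambda=-\ii[H_\Lambda,\cdot\,]+\sum_{\mu=1}^{d^{2k}}\mathcal D[L_{\Lambda,\mu}],
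\end{equation}
where $\mathcal D[L](\rho)=L\rho L^\dagger-\frac12\{L^\dagger L,\rho\}$. The terms are piecewise continuous in time. Both $d$ and $k$ are constants, and by padding we take $d$ to be a power of two. Suppose that at all times
\begin{equation}\label{bounds}
\norm{H_\Lambda}\le h_\Lambda,\qquad
\Bigl\lVert\sum_\mu L_{\Lambda,\mu}^\dagger L_{\Lambda,\mu}\Bigr\rVert\le a_\Lambda^2 .
\end{equation}
A \emph{local strength} is any $g>0$ such that, for every site $v$,
\begin{equation}\label{g}
\sum_{\Lambda\ni v}h_\Lambda+\Bigl(\sum_{\Lambda\ni v}a_\Lambda\Bigr)^2\le g .
\end{equation}
We put $X=N(1+g\tau)/\epsilon$, and $\tO$ hides powers of $\log X$. Errors of channels are measured in the diamond norm, which dominates the $(1\to1)$-norm used in Ref.~\cite{KBGKE}.

Since every gate will be counted, the input has to be specified. We call $\mcL$ \emph{computable} if each term has a description of $\tO(1)$ bits with the following property. Given the description and integers $j\le J$, a fixed classical algorithm runs in time $\poly(\log XJ)$ and returns operators $H,L_\mu$ that obey \eqref{bounds}. Their Liouvillian is within $g\,\poly(X)/J$ of the average of $\mcL_\Lambda$ over the $j$th of $J$ equal parts of $[0,\tau]$. Only $J\le\poly(X)$ is needed. All constant Liouvillians qualify. So do efficiently evaluable ones with Lipschitz constant at most $g^2\poly(X)$, and arbitrarily rapid ones whose averages can be computed. A schedule of $\OO(1+g\tau)$ computable pieces can be simulated piece by piece within the bounds below.

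Fix a power of two $D$ with $N^k\le D<2N^k$, and give each term the multiplicity
\begin{equation}
n_\Lambda=\bigl\lceil D\,(h_\Lambda/g+a_\Lambda/\sqrt g)\bigr\rceil .
\end{equation}
Then $\sum_{\Lambda\ni v}n_\Lambda\le3D$. The \emph{coupling list} of $v$ has $\OO(D)$ positions. It contains each pair $(\Lambda,c)$ with $v\in\Lambda$ and $1\le c\le n_\Lambda$ exactly once, and is otherwise blank. The \emph{input size} $B$ is the number of bits of a random-access table from which any list entry, multiplicity, or description can be found in time $\tO(1)$. One can always store the descriptions and the partial sums of the multiplicities and use binary search. We may therefore assume $B\le\tO(N+K)$.

\paragraph{Main result.}
The circuits below consist of one- and two-qubit gates on arbitrary pairs of qubits. They contain no oracle and no quantum random-access memory.

\begin{theorem}[\bf Simulation on arbitrary graphs]\label{main}
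Let $\mcL$ be a computable $k$-local Liouvillian on $N$ sites, with local strength $g$ and input size $B$, and let $0<\epsilon\le1/2$. There is a unitary circuit of
\begin{equation}
\text{size }\tO\bigl((N+B)(1+g\tau)\bigr),\quad \text{depth }\tO(1+g\tau),
\end{equation}
which, once its ancillas are discarded, is within $\epsilon$ of $T_\mcL(\tau,0)$. In particular, size $\tO((N+K)(1+g\tau))$ suffices.
\end{theorem}

By the Solovay-Kitaev theorem \cite{DN}, the same bounds hold over a finite universal gate set closed under inverses. We first draw two consequences.

\begin{implication}[\bf Nearly optimal dissipative Church-Turing theorem]
Suppose each site belongs to $\OO(1)$ computable terms, each with $h_\Lambda,a_\Lambda=\OO(1)$. Then the evolution for time $\tau\ge1$ can be simulated with size $\tO(N\tau)$ and depth $\tO(\tau)$.
\end{implication}

Indeed, $g=\OO(1)$ and $K=\OO(N)$. The size is optimal up to logarithmic factors. For integers $1\le\tau\le2^N$ there are bounded Hamiltonians on a chain, constant on unit time intervals, whose simulation to constant error needs $\tilde\Omega(N\tau)$ gates, even with ancillas and nonlocal gates \cite{HHKL}. A dissipative computer \cite{VWC} of bounded degree, however it is wired, thus gains at most a polylogarithmic factor over circuits in either spacetime volume or running time.

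\begin{implication}[\bf Fewer gates than terms]
Let the sites fill a cube in $\mathbb Z^\nu$, with $\nu$ fixed. Allow bounded single-site terms and, for pairs at distance $r$, terms with $h_\Lambda,a_\Lambda=\OO(r^{-\nu})$. Suppose the descriptions of the terms can be computed from the positions in time $\tO(1)$. Then size $\tO(N\tau)$ and depth $\tO(\tau)$ suffice for $\tau\ge1$.
\end{implication}

Summing over all displacements gives $g=\OO(\log^2N)$. One coupling list, indexed by displacement, serves all sites if entries that leave the cube are read as blank. Hence $B=\tO(N)$, although $K$ is of order $N^2$. Likewise, take Hamiltonian couplings of strength $\OO(N^{1-k})$ on all $k$-subsets, with descriptions computable from the subset in time $\tO(1)$, and add dissipation of bounded degree and strength. The size is again $\tO(N\tau)$.

Theorem~\ref{main} has limits. The power of the logarithm is large, and on lattices with short-range terms it does not improve on Refs.~\cite{Kitchen,TYM,SWYZ}. Moreover, Eq.~\eqref{g} adds jump amplitudes rather than rates. For $K\ge N$ terms of unit strength and degree $\Delta$, the size is $\tO(K\Delta^2\tau)$ for $\tau\geq 1$, or $\tO(K\Delta\tau)$ if only the Hamiltonian has large degree. The first of these improves on the generic bound $\tO(K^2\tau)$ only if $\Delta^2\ll K$.

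Finally, the polynomial bound of Ref.~\cite{KBGKE} holds for every piecewise continuous time dependence. A polylogarithmic bound cannot.

\begin{theorem}[\bf Cost of arbitrary time dependence]\label{lower}
For arbitrarily small $\epsilon$ there is a piecewise constant two-local Hamiltonian on $N=\Theta(\sqrt{\log(1/\epsilon)})$ qubits, with $g=\tau=1$, whose simulation to error $\epsilon$ needs $2^{\Omega(\sqrt{\log(1/\epsilon)})}$ gates.
\end{theorem}

This is proved in the last section of the Appendix.

\paragraph{Proof of Theorem~\ref{main}.}
We (i) fix parameters and (ii) write a short time step as a very long product of weak rotations. We then (iii) execute this product in low depth but with faults, (iv) write the required correction as another such product, and (v) iterate. The three theorems quoted along the way are proved in the Appendix.

(i) Rescale time so that $g=1$. Let $w\ge\log_2X$ be a power of two that exceeds a sufficiently large constant. An error is \emph{negligible} if it is at most $\poly(X)2^{-\Omega(w)}$. A circuit is \emph{cheap} if it has size $(N+B)\poly(w)$ and depth $\poly(w)$. We divide $[0,\tau]$ into $m=\lceil\tau w^{c_0}\rceil$ steps of length $\delta\le w^{-c_0}$, where $c_0$ is a constant fixed in the Appendix. It is enough to simulate one step by a cheap circuit with negligible error. A large enough $w=\Theta(\log X)$ then makes the sum of the $m$ errors smaller than $\epsilon$.

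(ii) Each site is given $\poly(w)$ ancillas. A \emph{program} $\mcP$ specifies an ordered product
\begin{equation}
U(\mcP)=\prod_{\Gamma\in\mcP}\e^{-\ii\theta_\Gamma R_\Gamma},
\end{equation}
where each $R_\Gamma$ is Hermitian and unitary. A label $\Gamma$ has a \emph{size} $1\le|\Gamma|\le w$, which is its order in perturbation theory, and $R_\Gamma$ acts on at most $k|\Gamma|$ sites. There may be superpolynomially many factors, but each can be computed from its label, and the total angle at each site is small. The full definition is in the Appendix. Theorem~\ref{first} provides a program $\mcP_1$ that dilates the time step up to a negligible error.

(iii) Consider a single rotation with $0\le2\theta\le\varphi\le\pi/4$. Define $\alpha,\beta\in[0,\pi/2)$ by
\begin{equation}\label{angles}
\tan^2\alpha=\frac{\tan\theta}{\tan(\varphi-\theta)},\quad
\tan^2\beta=\tan\theta\,\tan(\varphi-\theta).
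\end{equation}
Write $\sigma^+=\ketbra10=(\sigma^-)^\dagger$. Rotate a control qubit in state $\ket0$ by $\e^{\beta(\sigma^+-\sigma^-)}$, apply $\ii R$ controlled on it, rotate it by $\e^{\alpha(\sigma^+-\sigma^-)}$, and measure it. The Kraus operators of outcomes $0$ and $1$ are
\begin{align}
\cos\alpha\cos\beta-\ii\sin\alpha\sin\beta\,R&=\sqrt{1-p}\;\e^{-\ii\theta R},\nonumber\\
\sin\alpha\cos\beta+\ii\cos\alpha\sin\beta\,R&=\sqrt p\;\e^{\ii\varphi R}\e^{-\ii\theta R}.\label{gadget}
\end{align}
Because $\tan x/x$ is increasing,
\begin{equation}\label{small}
\beta^2\le\alpha^2\le2\theta/\varphi,\qquad p\le\alpha^2+\beta^2\le4\theta/\varphi .
\end{equation}
We call outcome $1$ a \emph{fault}. Its probability does not depend on the input, and its effect is a known rotation by $\varphi$.

This is a variant of the fractional-query gadget of Cleve, Gottesman, Mosca, Somma, and Yonge-Mallo \cite{CGMSY}. Their faults have a constant angle and are handled by undoing a whole segment. We instead make $\varphi$ small, so that faults can be treated perturbatively and everywhere at once.

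Few controls are excited, so all rotations of a program can be run by one cheap circuit, which afterwards applies $\e^{-\ii\varphi R}$ for each fault (Theorem~\ref{run}). If $\Gamma$ has suffered $f_\Gamma$ faults of angle $\varphi_\Gamma$, the circuit has applied
\begin{equation}\label{E}
E=\prod_\Gamma\e^{-\ii f_\Gamma\varphi_\Gamma R_\Gamma}\;
\prod_\Gamma\e^{-\ii(\theta_\Gamma-f_\Gamma\varphi_\Gamma)R_\Gamma}.
\end{equation}

(iv) What remains to be applied is $U(\mcP)E^\dagger$. In this product every exponent occurs twice, with opposite signs. The first order therefore cancels, and only commutators remain. Theorem~\ref{correct} turns them into a new program that obeys the same bounds as $\mcP$ and whose smallest size is at least twice as large.

(v) Starting from $\mcP_1$, we execute $\mcP_r$, obtain a unitary $E_r$, and pass to the correction $\mcP_{r+1}$. With fresh ancillas in their initial states,
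\begin{equation}
U(\mcP_{r+1})E_r\approx U(\mcP_r)
\end{equation}
up to a negligible error in operator norm. All sizes in $\mcP_r$ lie between $2^{r-1}$ and $w$. After $r_*=1+\log_2w$ rounds the remaining program is therefore empty, and $E_{r_*}\cdots E_1\approx U(\mcP_1)$. This holds for every record of faults allowed by Theorem~\ref{run}, and the distribution of the record does not depend on the input. The averaged channel thus has negligible error in diamond norm. Each round is cheap, including its classical processing. Deferring the measurements makes the circuit unitary. \hfill$\square$

\paragraph{Conclusion.}
Nearly optimal simulation of dissipative dynamics needs a bound on the interaction strength per site, but it does not need a lattice. The circuit model matches open systems of bounded degree in both size and depth up to polylogarithmic factors, and it does the same for a broad class of long-range systems. It remains open whether $(\sum a_\Lambda)^2$ in Eq.~\eqref{g} can be replaced by $\sum a_\Lambda^2$, and how far the power of the logarithm can be lowered.

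\appendix
\section{\textbf{\textsc{Appendix}}}

We first collect the circuit primitives and define programs. We then prove the three theorems used above, followed by Theorem~\ref{lower}. Throughout, $g=1$.

A computation is \emph{efficient} if it takes time $\poly(w)$, with read access to the input table and to a table of the faults recorded so far in the current time step. Rotation angles are computed to $\poly(w)$ digits. The resulting rounding errors are negligible, and we do not mention them again. A unitary $V$ \emph{block encodes} $Y$ with normalization $x$ if $\langle0|V|0\rangle=Y/x$, where $\ket0$ is the zero state of its ancillas.

\section{Parallel access and sparse registers}

We use the routing method of Beals \emph{et al.}\ \cite{Beals}. Suppose there are $n\le2^{\OO(w)}$ requests and targets, each of $\poly(w)$ qubits, with addresses in superposition. Each of the following operations has a circuit of size $n\,\poly(w)$ and depth $\poly(w)$:

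(a) every request reads the table entry it addresses;

(b) every request is swapped with the quantum register it addresses, provided the addresses are distinct.

To obtain these circuits, one sorts requests and targets together by a reversible sorting network. One then copies along runs of equal addresses by a prefix tree, or swaps neighbors, and reverses the sort. By (a), all sites can run efficient computations coherently and in lockstep within one cheap circuit.

We also need very many qubits per site, called \emph{modes}, of which few are excited. Storing only the positions of the excitations is a technique of Refs.~\cite{BCG,CW}, also used for local baths in Refs.~\cite{Kitchen,TYM,SWYZ}. Let each site have at most $Z=2^{\OO(w^3)}$ modes. Put $q=w^4$, and let $Q$ project onto the states with at most $q$ excitations at each site. These states are stored as sorted lists, on $\poly(w)$ qubits per site. We write $\hat n_i=\sigma_i^+\sigma_i^-$.

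\begin{lemma}[Truncation]\label{trunc}
Let all modes start in $\ket0$ and evolve with the anti-Hermitian generator $A(u)=A_0(u)+\sum_iA_i(u)$. Suppose that $A_0$ commutes with every $\hat n_i$ and that $A_i=F_i\sigma_i^+-F_i^\dagger\sigma_i^-$, where $F_i$ acts on no mode. Put $\zeta_i=\int\norm{F_i(u)}\dd u$. If $\sum_i\zeta_i^2\le1$ for the modes of each site, then replacing every $A_i$ by $QA_iQ$ changes the final state negligibly.
\end{lemma}

\begin{proof}
For a set $I$ of modes let $\hat n_I=\prod_{i\in I}\hat n_i$. The untruncated state obeys
\begin{equation}
\partial_u(\hat n_I\psi)=A\hat n_I\psi+\sum_{i\in I}[\hat n_i,A_i]\,\hat n_{I\setminus i}\psi ,
\end{equation}
and $\norm{[\hat n_i,A_i]}=\norm{F_i}$. Induction on $|I|$ gives $\norm{\hat n_I\psi(u)}\le\prod_{i\in I}\int_0^u\norm{F_i}$. At any time, the probability that some site has $q$ or more excitations is therefore at most $N/q!$.

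The difference of the two generators annihilates all other configurations and has norm at most $2\sum_i\norm{F_i}$. Since $\sum_i\zeta_i\le N\sqrt Z$, Duhamel's formula bounds the error by $2N\sqrt{ZN/q!}$, which is negligible.
\end{proof}

From now on $\sigma_i^+$ denotes the truncated operator when it acts on lists. It acts on one site, and we let it vanish on strings that are not valid lists.

\begin{lemma}[Collective excitations]\label{block}
Let $I$ be the modes of one site whose binary names have a given prefix, and let $|f(i)|\le1$. Then $|I|^{-1/2}\sum_{i\in I}f(i)\sigma_i^+$ has a block encoding with normalization $\sqrt q$. The encoding is efficient if $f$ is.
\end{lemma}

\begin{proof}
Given a list $Y$, prepare a uniform superposition of $i\in I$, and rotate a flag so that it stays in $\ket0$ with amplitude $f(i)$. Raise a second flag if $Y$ is invalid, is full, or contains $i$. Otherwise replace $(Y,i)$ by $Y\cup\{i\}$ together with the position of $i$ in that list. This map and its inverse are efficient, so it can be carried out reversibly. Finally, undo the preparation of a uniform superposition of the $q$ positions. The amplitude from $Y$ to $Y\cup\{i\}$ with all ancillas zero is $f(i)/\sqrt{q|I|}$.
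\end{proof}

\section{Trees and programs}

The labels of a program are trees that record how a term arose from commutators. They involve an integer $\ell=\Theta(w^2)$, fixed in the next section, and small numbers $x$ and $\varphi$, fixed in Lemma~\ref{code}. Each tree $\Gamma$ has a support, a size $|\Gamma|$, and a weight $\omega(\Gamma)$. There are three kinds of node.

A \emph{coupling leaf} consists of a pair $(\Lambda,c)$ from a coupling list, a string $y\in\{0,1\}^\ell$, an integer $1\le b\le\ell$, and a sign. It has support $\Lambda$, size $1$, and weight $x2^{-\ell}/D$.

A \emph{fault leaf} is a recorded fault. If the fault occurred on the tree $\Gamma$, the leaf has the support and size of $\Gamma$, and its weight is the fault angle
\begin{equation}
\varphi_\Gamma=\varphi\,2^{-|\Gamma|}.
\end{equation}
The table lists, for each site, the faults whose support contains it, together with their trees. Each of the $r_*$ rounds adds fewer than $w$ faults to a list, so no list is longer than $w^2$.

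An \emph{inner node} has an ordered sequence of children, a time stamp in $\{1,\dots,2^w\}$, and $\OO(1)$ further bits per child. Its support is the union of the supports of its children, and its size is the sum of their sizes. Its weight is $2^{-w}$ times the product of their weights.

A tree is \emph{admissible} if its root is an inner node, its size is at most $w$, the supports of its leaves form a connected hypergraph, and every only child is a coupling leaf. An admissible tree has at most $w$ leaves, at most twice as many inner nodes as leaves, and at most $kw$ sites in its support. It contains a coupling leaf or at least two fault leaves.

\begin{lemma}[Codes for trees]\label{code}
There is a constant $\kappa\ge1$ with the following property. Put
\begin{equation}\label{param}
\varphi=w^{-2\kappa-2},\quad\lambda=w^{-2\kappa-4},\quad x=\tfrac12\lambda w^{-\kappa}.
\end{equation}
For every site $v$, the admissible trees whose support contains $v$ have an efficiently decodable prefix-free code, with lengths $\len_v(\Gamma)=\OO(w^3)$, such that
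\begin{equation}\label{codebound}
2^{|\Gamma|}\omega(\Gamma)\le\lambda\,2^{-\len_v(\Gamma)}.
\end{equation}
In particular,
\begin{equation}\label{load}
\sum_{\Gamma:\,v\in\supp\Gamma}2^{|\Gamma|}\omega(\Gamma)\le\lambda .
\end{equation}
\end{lemma}

\begin{proof}
Let $\Gamma$ have $n_1$ coupling leaves, $n_2$ fault leaves, and $n_3$ inner nodes. First write down the number of nodes, the shape of the tree, the kind of each leaf, and the data of the inner nodes.

Next list the leaves, beginning with the leftmost one whose support contains $v$. At each later stage take the leftmost unlisted leaf that meets the union of the listed supports. By connectedness this reaches every leaf. Specify a leaf by its position in the tree, the smallest site it shares with that union, and its position in the coupling list or fault list of that site. For the first leaf use the site $v$. The shared site is one of at most $kw$ known sites, so it takes $\OO(\log w)$ bits. For a coupling leaf append $y$, $b$, and the sign.

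The length of each field is determined by the earlier fields, so the code is prefix-free. A decoder follows the pointers, checks that the tree is admissible, and checks that the listing rule was obeyed. Apart from time stamps, strings $y$, and $\log_2D$ bits of each position in a coupling list, the code uses $\OO(\log w)$ bits per leaf. Hence, for a constant $\kappa$ that does not depend on $x$ or $\varphi$,
\begin{equation}
2^{\len_v(\Gamma)}\le w^{\kappa(n_1+n_2)}\,(2^\ell D)^{n_1}\,2^{wn_3}.
\end{equation}
By the definition of the weights,
\begin{equation}
2^{|\Gamma|}\omega(\Gamma)=(2x2^{-\ell}/D)^{n_1}\varphi^{n_2}2^{-wn_3}.
\end{equation}
The product of the two right-hand sides is $(2xw^\kappa)^{n_1}(\varphi w^\kappa)^{n_2}=\lambda^{n_1+n_2/2}$. This is at most $\lambda$, because $n_1\ge1$ or $n_2\ge2$. Kraft's inequality now gives \eqref{load}.
\end{proof}

A \emph{program} is a set of admissible trees $\Gamma$, each with an angle $0\le\theta_\Gamma\le\omega(\Gamma)$ and a Hermitian unitary $R_\Gamma$ on its support. The trees are ordered by the time stamp of the root, with ties broken lexicographically. Membership, the angle, and a circuit for $R_\Gamma$ must be efficiently computable from $\Gamma$. That circuit may contain table reads.

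Both of our constructions of programs start from the same identity. Let $A(u)$, $0\le u\le u_*$, be piecewise constant and anti-Hermitian, and let $U_s(u',u)$ be the propagator of $sA$. Put $U_s=U_s(u_*,0)$ and $\mcU_u(Y)=U_s(u_*,u)YU_s(u_*,u)^\dagger$. Then $U_0$ is the identity, $\partial_sU_s=G(s)U_s$, and
\begin{align}
G(s)&=\int_0^{u_*}\mcU_u(A(u))\,\dd u,\label{G}\\
\mcU_u(Y)&=Y+s\int_u^{u_*}\mcU_{u'}([A(u'),Y])\,\dd u'.\label{iter}
\end{align}
The first formula is Duhamel's, and the second follows by differentiating in $u$. The next lemma converts an expansion of $G$ into rotations.

\begin{lemma}[From generators to rotations]\label{rot}
Suppose that for $0\le s\le1$, up to a negligible error,
\begin{equation}\label{words}
\ii G(s)=\sum_\eta c_\eta s^{p_\eta}W_\eta ,
\end{equation}
with unitaries $W_\eta$, integers $0\le p_\eta<w$, and $c_\eta\ge0$, $\sum_\eta c_\eta\le N$. Add a qubit in state $\ket+$ to every site. Using the qubit at the smallest site in the support of $W_\eta$, define
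\begin{equation}\label{R}
R_{\eta,\pm}=\ketbra01\otimes W_\eta^{\pm1}+\ketbra10\otimes W_\eta^{\mp1}.
\end{equation}
For $j=1,\dots,2^w$ in turn, apply all rotations $\e^{-\ii\theta R_{\eta,\pm}}$ in any order, with
\begin{equation}\label{theta}
\theta=2^{-w-1}c_\eta\,(j2^{-w})^{p_\eta}.
\end{equation}
Up to a negligible error, this applies $U_1$ and restores the added qubits. The same holds on a subspace if \eqref{words} holds there and the right-hand side commutes with the projector onto it.
\end{lemma}

\begin{proof}
Each $R_{\eta,\pm}$ is Hermitian and unitary, and $R_{\eta,+}+R_{\eta,-}=\sigma^x\otimes(W_\eta+W_\eta^\dagger)$. So the Hamiltonian $\frac12\sum_{\eta,\pm}c_\eta s^{p_\eta}R_{\eta,\pm}$ preserves the state of the added qubits. On the rest it acts as the Hermitian part of the right-hand side of \eqref{words}, which is negligibly far from the Hermitian operator $\ii G(s)$. The stated rotations are the first-order product formula for this Hamiltonian, with error $\OO((N^2+wN)2^{-w})$.
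\end{proof}

\section{From a Liouvillian to a program}

\begin{theorem}[\bf The first program]\label{first}
For a large enough constant $c_0$ there is a program $\mcP_1$ with the following property. Applying $U(\mcP_1)$ to the system and to ancillas in states $\ket0$ and $\ket+$, and then discarding the ancillas, gives the propagator of the time step up to a negligible error.
\end{theorem}

\begin{proof}
\emph{Dilation.} We begin with the standard repeated-interaction model. Cut the step into $M=2^w$ bins, and let $H_{\Lambda,t}$ and $L_{\Lambda,t,\mu}$ be the operators computed for bin $t$. Place a mode $(\Lambda,t,\mu)$ at the smallest site of $\Lambda$. Parametrize the step by $u\in[0,1)$. For $u$ in bin $t$, put $A=\sum_\Lambda A_\Lambda$ with
\begin{equation}
A_\Lambda(u)=-\ii\delta H_{\Lambda,t}+\sqrt{\delta M}\sum_\mu\bigl(L_{\Lambda,t,\mu}\sigma^+_{\Lambda,t,\mu}-\mathrm{h.c.}\bigr).
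\end{equation}
Then $\norm A=\OO(K\sqrt M)$.

Expand the conjugation by $\e^{A/M}$ to second order, and trace out the modes of the bin, which start in $\ket0$. The result is $\mathrm{id}+(\delta/M)\mcL^{(t)}+\OO(K^3M^{-3/2})$, where $\mcL^{(t)}$ is the Liouvillian of the computed operators. The true propagator of the bin is $\mathrm{id}+(\delta/M)\mcL^{\mathrm{av}}+\OO(K^2M^{-2})$, where $\mcL^{\mathrm{av}}$ is the average over the bin. By computability, $\mcL^{(t)}-\mcL^{\mathrm{av}}$ is negligible. Summing over the bins shows that $U_1$ dilates the time step with negligible error.

At each site $\sum_i\zeta_i^2\le d^{2k}\delta\le1$. By Lemma~\ref{trunc} we may store the modes as lists and use the truncated operators. Each $A_\Lambda$ is still supported on $\Lambda$.

\emph{Integrated couplings.} Although $A_\Lambda(u)$ is large, its integrals are small. For a real function $|f|\le1$ with bin averages $f_t$, let
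\begin{equation}
A_\Lambda[f]=\int_0^1f(u)A_\Lambda(u)\,\dd u=\frac1M\sum_tf_tA_\Lambda\big|_{\text{bin }t}.
\end{equation}
Expand $H_{\Lambda,t}$ and $L_{\Lambda,t,\mu}$ in the $\OO(1)$ Pauli strings on $\Lambda$. All coefficients have modulus at most $n_\Lambda/D$. In the Hamiltonian part, each string is multiplied by a scalar average over $t$. This is block encoded by preparing a uniform $t$, rotating a flag, and undoing the preparation. In the remaining part, each string is multiplied by an operator of the form in Lemma~\ref{block}, or by its adjoint.

A linear combination therefore block encodes $A_\Lambda[f]$ with normalization $\OO(\sqrt{\delta q}\,n_\Lambda/D)$. We fix $c_0$ so that this is at most
\begin{equation}
x_\Lambda=xn_\Lambda/D,
\end{equation}
and add a flag rotation to make it equal to $x_\Lambda$. Thus $\norm{A_\Lambda[f]}\le x_\Lambda$ and $\sum_{\Lambda\ni v}x_\Lambda\le3x$.

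Let $V$ be this block encoding. It is efficient whenever $f_t$ is. Its ancillas form a register at the smallest site of $\Lambda$, shared by all encodings at that site. Let $S$ be the reflection about the zero state of this register. The operator
\begin{equation}\label{letters}
\frac{x}{2D}\sum_{c=1}^{n_\Lambda}(V+SVS)
\end{equation}
commutes with $S$ and acts as $A_\Lambda[f]$ when the register is in the zero state.

\emph{Separating the time ordering.} Insert \eqref{iter} into \eqref{G} repeatedly. This gives
\begin{equation}\label{series}
G(s)=\sum_{p=0}^{w-1}s^pY_p(1)+s^w\!\int_0^1\!\mcU_u([A(u),Y_{w-1}(u)])\,\dd u ,
\end{equation}
where $Y_p(u)$ is the integral of $[A(u_p),\dots[A(u_1),A(u_0)]\dots]$ over $0<u_0<\dots<u_p<u$.

Let $u^{(i)}$ be the $i$th binary digit of $u$. For $a\in\{0,1\}$ define
\begin{equation}
f^a_{b,y}(u)=\mathbf 1[u^{(b)}=a]\,(-1)^{\sum_{i<b}y_iu^{(i)}} .
\end{equation}
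Averaging over $y$ tests whether the first $b-1$ digits of two numbers agree. Hence
\begin{equation}\label{order}
\mathbf 1[u<u']=\sum_{b=1}^\ell2^{-\ell}\sum_{y}f^0_{b,y}(u)f^1_{b,y}(u'),
\end{equation}
unless the first $\ell$ digits all agree, in which case the right-hand side is zero.

Use \eqref{order} for the $p$ constraints $u_{i-1}<u_i$. This changes the integrand on a set of measure at most $p2^{-\ell}$, and the integrand has norm $2^{\OO(w^2)}$. We fix $\ell=\Theta(w^2)$ so that the change in $Y_p(u)$ is at most $2^{-w}$. The integrals now factorize, and $Y_p(u)$ becomes
\begin{equation}\label{fact}
2^{-\ell p}\sum\bigl[A_{\Lambda_p}[f_p],\dots\bigl[A_{\Lambda_1}[f_1],A_{\Lambda_0}[f_0]\bigr]\dots\bigr].
\end{equation}
The sum runs over $\Lambda_0,\dots,\Lambda_p$ and $(b_1,y_1),\dots,(b_p,y_p)$. Here $f_i=f^1_{b_i,y_i}f^0_{b_{i+1},y_{i+1}}$, except that the first factor is absent for $i=0$ and the second is the indicator of $[0,u)$ for $i=p$.

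A term vanishes unless each $\Lambda_i$ with $i\ge1$ meets the union of its predecessors, and that union has at most $kw$ sites. The norm of \eqref{fact} is therefore at most $3Nx\,(6\ell kwx)^p\le N2^{-p}$. The remainder in \eqref{series} is then $\OO(KN2^{-w/2})$, which is negligible.

\emph{The program.} Set $u=1$ in \eqref{fact}, and keep only the sequences that satisfy this overlap condition. Each $f_i$ is a product of functions of single digits, so its bin averages are efficiently computable. Substitute \eqref{letters} and expand the commutators into $2^p$ products. Give position $0$ the value $b_0=1$ and a dummy string $y_0$, over which we average. We obtain \eqref{words} on the subspace where the block-encoding registers are zero, with
\begin{equation}
c_\eta=(x2^{-\ell}/2D)^{p+1}.
\end{equation}
Each $W_\eta$ is a phase times a product of $p+1$ unitaries $V$ or $SVS$.

A rotation of Lemma~\ref{rot} is now labeled by one inner node above $p+1$ coupling leaves. The node stores the time stamp, the sign in \eqref{R}, and the side on which each factor was multiplied. This tree is admissible, and $c_\eta$ is at most the product of the leaf weights. Hence $\theta_\Gamma\le\omega(\Gamma)$. Summing \eqref{load} over the sites gives $\sum_\eta c_\eta\le N\lambda$, so Lemma~\ref{rot} applies.
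\end{proof}

\section{Executing a program with faults}

\begin{theorem}[\bf Parallel execution]\label{run}
For every program there is a cheap circuit that does the following, up to a negligible error in diamond norm. It draws a set of faults from a distribution that does not depend on the input, applies the unitary \eqref{E}, and records the faults. Every site lies in the support of fewer than $w$ of these faults.
\end{theorem}

\begin{proof}
\emph{Slots.} Give each site $v$ one mode, called a \emph{slot}, for every string of length $\log_2Z$, where $\log_2Z=\OO(w^3)$ bounds the code lengths. A slot $z$ belongs to the tree $\Gamma$ of the program if $v$ is the smallest site of $\supp\Gamma$ and $z$ begins with the code of $\Gamma$.

Split the rotation of $\Gamma$ equally among its slots. Each of them has angle $\theta_z=\theta_\Gamma2^{\len_v(\Gamma)}/Z$ and fault angle $\varphi_z=\varphi_\Gamma$. Slots inherit the support and the order of their trees, with ties broken by $z$. By \eqref{param}--\eqref{load}, for every slot $z$ and every site $v$,
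\begin{equation}\label{slots}
\frac{\theta_z}{\varphi_z}\le\frac1{w^2Z},\qquad
\sum_{z:\,v\in\supp z}\frac{\theta_z}{\varphi_z}\le\frac1{w^2}.
\end{equation}

Use each slot as the control of a gadget \eqref{gadget}, with $\alpha_z=\beta_z=0$ for unused slots. The controls are distinct. We may therefore perform all $\beta$ rotations first, then the ordered product of the controlled $\ii R_z$, then all $\alpha$ rotations, and finally all measurements. This applies the right-hand product in \eqref{E}. Since all Kraus operators are proportional to unitaries, the faults are independent of each other and of the input.

\emph{Chains.} A \emph{chain} is an increasing sequence of slots in which consecutive supports overlap. Mark the slots independently, with probabilities at most $4\theta_z/\varphi_z$. By \eqref{slots}, the expected number of marked chains of length $w$ is at most
\begin{equation}\label{chain}
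\frac{4N}{w^2}\Bigl(\frac{4kw}{w^2}\Bigr)^{w-1},
\end{equation}
which is negligible. By \eqref{small}, this applies to the faults. It also applies to the slots that are excited after the $\beta$ rotations, since these rotations create a product state.

\emph{Rotating the controls.} At each site, $\sum_z(\alpha_z+\beta_z)^2\le8/w^2$. The controlled operations commute with all $\hat n_z$. By Lemma~\ref{trunc} we may store the slots as lists, with negligible error at every stage.

The $\alpha$ rotations of one site are generated by $\sum_z\alpha_z(\sigma_z^+-\sigma_z^-)$. The numbers $\sqrt Z\alpha_z\le1$ are computed efficiently by decoding $z$. Lemma~\ref{block} thus block encodes the truncated generator with normalization $2\sqrt q$. From a block encoding of a Hamiltonian with normalization $a$, its evolution for unit time can be implemented to error $2^{-w}$ with $\OO(a+w)$ controlled uses of the encoding and its inverse, and polynomially many other gates \cite{GSLW}. Doing this at all sites in lockstep is cheap. The $\beta$ rotations are treated in the same way.

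\emph{The controlled operations.} Working coherently in the list basis, decode the excited slots and declare them pending. Then repeat the following stage $w$ times.

Each pending slot issues one record for each site of its support. Sort the records by site and by slot order. Select the slots that come first at all of their sites. The selected slots have disjoint supports, so no site owns more than one of them. The owner fetches the at most $kw$ registers of the support, computes the gate list of $\ii R_z$, executes it, and returns the registers. The lists of slots are not among the fetched registers. A gate list held in a register is executed instruction by instruction, with controlled swaps and controlled rotations, at cost $\poly(w)$. Each instruction is accompanied by one table read, possibly a dummy, so that the sites stay in lockstep. The selected slots then cease to be pending.

This procedure changes only the order of operations with disjoint supports. A slot that is pending after $j$ stages was blocked by an earlier overlapping slot that was pending after $j-1$ stages. It therefore ends a chain of length $j+1$. By \eqref{chain}, all excited slots are served, except on a component of negligible norm. The schedule and the gate lists are functions of the slot lists, which have not changed, so they are uncomputed exactly. There are $N\poly(w)$ records, so the circuit is cheap.

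\emph{Faults.} After the $\alpha$ rotations, measure the lists. By \eqref{chain}, conditioning on the absence of a fault chain of length $w$ changes the distribution negligibly. Faults that share a site form a chain, so each site meets fewer than $w$ of them. The same scheduling procedure now applies the left-hand product in \eqref{E}, where each $\e^{-\ii\varphi_zR_z}$ takes two controlled uses of $R_z$. One more sort enters the faults and their trees into the lists of the sites.
\end{proof}

\section{Correcting the faults}

\begin{theorem}[\bf Doubling of the order]\label{correct}
Let $E_r$ result from executing $\mcP_r$, with $r\le r_*$. There is a program $\mcP_{r+1}$ that, with one new qubit in state $\ket+$ per site, applies $U(\mcP_r)E_r^\dagger$ up to a negligible error. Each of its trees has at least twice the smallest size in $\mcP_r$. The polynomials that bound its efficiency do not depend on $r$.
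\end{theorem}

\begin{proof}
By \eqref{E}, $U(\mcP_r)E_r^\dagger$ is an ordered product of rotations $\e^{-\ii\vartheta_jR_j}$, which we call \emph{items}. Each tree of $\mcP_r$ gives two items, with angles $\pm\theta_\Gamma$. Each new fault gives two items, with angles $\pm\varphi_\Gamma$. An item has the size $|j|$, support, and weight of its tree or fault leaf, and $|\vartheta_j|$ is at most that weight. Put $A(u)=A_j=-\ii\vartheta_jR_j$ for $j-1\le u<j$. Then $U_1=U(\mcP_r)E_r^\dagger$, and
\begin{equation}\label{items}
\sum_jA_j=0,\qquad\sum_j2^{|j|}|\vartheta_j|\le2N(\lambda+w\varphi)\le N .
\end{equation}

Expand \eqref{G} with \eqref{iter}, splitting every integral according to the items. Apply \eqref{iter} to a nested commutator whenever the sizes of its items sum to at most $w$, and stop otherwise. The process terminates because all sizes are positive. The terms that no longer contain $\mcU$ are
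\begin{equation}\label{kept}
s^p\gamma\,[A_{j_p},\dots[A_{j_1},A_{j_0}]\dots],
\end{equation}
for $j_0\le\dots\le j_p$ and $\sum_i|j_i|\le w$. Here $\gamma\le1$ is the volume of the ordered integration region. It equals the inverse of the product of the factorials of the multiplicities in $(j_0,\dots,j_p)$.

The terms with $p=0$ cancel by \eqref{items}. A term with $p\ge1$ vanishes unless each item after the first meets the union of its predecessors, and we keep only the sequences for which this holds. Expand each commutator into $2^p$ products. This gives the form \eqref{words}, with $c_\eta=\gamma\prod_i|\vartheta_{j_i}|$ and with $W_\eta$ a phase times a product of the $R_{j_i}$.

Label each rotation of Lemma~\ref{rot} by a new inner node whose children are the items. A tree enters as a subtree and a fault as a leaf. The node stores the time stamp and the sign in \eqref{R}. For each child it also stores which of the two items is meant and on which side it was multiplied. The resulting tree is admissible and has $\theta_\Gamma\le\omega(\Gamma)$. Its root has at least two children, which proves the claim about sizes.

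Different products and different time stamps give different trees. Summing \eqref{load} over the sites therefore gives
\begin{equation}\label{total}
\sum2^p\prod_{i=0}^p2^{|j_i|}|\vartheta_{j_i}|\le N\lambda ,
\end{equation}
where the sum runs over the kept sequences with $p\ge1$. In particular, $\sum_\eta c_\eta\le N$.

Now consider a nonzero stopped term. It consists of a kept sequence or a single item, followed by one more item, and its total size exceeds $w$. The conjugation $\mcU$ preserves its norm, and its integration region has volume at most $1$. By \eqref{items} and \eqref{total}, the stopped terms have total norm at most
\begin{equation}
2^{-w}\cdot2N\,(N+N\lambda),
\end{equation}
which is negligible. Lemma~\ref{rot} now applies.

It remains to check that efficiency does not deteriorate with $r$. Membership is tested node by node, by checking the round, order, and overlap of the children. The angle is a product of one explicit factor per node, each with $\poly(w)$ digits. A tree has at most $3w$ nodes, whatever the value of $r$.

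To build $R_\Gamma$, replace each fault leaf recursively by its stored tree. For $\Gamma\in\mcP_{r+1}$, this produces $|\Gamma|\le w$ coupling leaves below $r+1$ levels of inner nodes. By \eqref{R}, each level uses every child twice and adds one control. The circuit thus contains at most $2^{r+1}w=\OO(w^2)$ controlled block encodings or their inverses. The expanded trees have $\poly(w)$ bits, so the fault table has $N\poly(w)$ bits.
\end{proof}

\section{Arbitrary time dependence is more expensive}

We prove Theorem~\ref{lower} by counting circuits, in the spirit of Refs.~\cite{PQSV,KBGKE}. We use a pulse identity of the kind studied in Ref.~\cite{CBC}.

\begin{proof}[Proof of Theorem~\ref{lower}]
Take $N=2^r$ qubits and $h_\Lambda=1/N$ for all $\Lambda$ with $1\le|\Lambda|\le2$, so that $g=1$. A rotation by an angle $a$ about a Pauli string of weight at most two takes time $N|a|$.

A Pauli string $P$ of weight between $3$ and $2^j+1$ can be written as $P=\ii P_1P_2$. Here $P_1$ and $P_2$ are anticommuting signed strings of weight at most $2^{j-1}+1$ that overlap in one site. For small $\theta>0$, let $\sin^22a=\sin\theta$ and $\tan2c=\sin2a$, with $a,c>0$ small. Then
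\begin{equation}
\e^{\ii aP_1}\e^{2\ii aP_2}\e^{-\ii aP_1}=\e^{\ii cP_2}\e^{\ii\theta P}\e^{\ii cP_2},
\end{equation}
because both sides equal $\cos2a\,(1+\ii\sin2a\,P_2)+\ii\sin^22a\,P$. So $\e^{\ii\theta P}$ is a product of five rotations about $\pm P_1$ and $\pm P_2$, with angles at most $2\sqrt\theta$. Iterating at most $r$ times, we write any $\e^{\ii\theta P}$ as at most $5^r\le N^3$ two-local rotations with angles at most $4\theta^{1/N}$.

Choose $\theta=4^{-N^2}$. For a set $F$ of nontrivial strings of $\sigma^z$ operators, put $U_F=\prod_{P\in F}\e^{\ii\theta P}$. Each $U_F$ is generated in time at most $2^N\cdot N^3\cdot N\cdot4\cdot4^{-N}$, which is less than $1$ for large $N$.

For $F\ne F'$ we have $U_F^\dagger U_{F'}=\e^{\ii\theta Y}$ with $Y$ diagonal. The eigenvalues of $Y$ have mean zero and mean square at least one, so their spread lies between $1$ and $2^{N+1}$. An equal superposition of two extremal eigenvectors shows that the two channels are at diamond distance at least $2\sin(\theta/2)>\theta/2$.

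Set $\epsilon=\theta/8$. Circuits that simulate the $2^{2^N-1}$ different $U_F$ are then more than $\theta/4$ apart. A circuit with $n$ gates involves at most $N+2n$ qubits. Rounding each gate to accuracy of order $\theta/n$ covers all such circuits by $2^{\OO(n(N^2+\log n))}$ balls of radius $\theta/8$. Each ball contains simulators of at most one $U_F$. Some $U_F$ therefore needs $\Omega(2^N/N^2)$ gates, and $N=\Theta(\sqrt{\log(1/\epsilon)})$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{KBGKE} M. Kliesch, T. Barthel, C. Gogolin, M. Kastoryano, and J. Eisert, Phys. Rev. Lett. \textbf{107}, 120501 (2011).
\bibitem{CW} R. Cleve and C. Wang, \emph{Efficient quantum algorithms for simulating Lindblad evolution}, ICALP 2017.
\bibitem{LW} X. Li and C. Wang, \emph{Simulating Markovian open quantum systems using higher-order series expansion}, ICALP 2023.
\bibitem{Query} C. Wang and C. Ye, arXiv:2609.17490; B. Chen, M. Gao, X. Wang, and S. Zhou, arXiv:2609.18757.
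\bibitem{Kitchen} J. Kitchen, arXiv:2609.31312.
\bibitem{CL} A. M. Childs and T. Li, Quantum Inf. Comput. \textbf{17}, 901 (2017).
\bibitem{Comm} X. Wang, S. Zhou, X. Wang, Y.-C. Zheng, S. Zhang, and T. Li, arXiv:2603.28602.
\bibitem{YLCT} X.-H. Yu, H. Li, J. I. Cirac, and R. Trivedi, \emph{Product formulae for simulating open quantum lattice models}, arXiv:2509.02268.
\bibitem{HHKL} J. Haah, M. B. Hastings, R. Kothari, and G. H. Low, SIAM J. Comput. \textbf{52}, FOCS18-250 (2023).
\bibitem{TYM} R. Trivedi, X. Yu, and D. Malz, arXiv:2609.36203.
\bibitem{SWYZ} Z. Shen, Y. Wu, X. Yuan, and Y. Zhang, arXiv:2610.05362.
\bibitem{MizL} K. Mizuta, arXiv:2609.26372.
\bibitem{Tran} M. C. Tran \emph{et al.}, Phys. Rev. X \textbf{9}, 031006 (2019).
\bibitem{CSTWZ} A. M. Childs, Y. Su, M. C. Tran, N. Wiebe, and S. Zhu, Phys. Rev. X \textbf{11}, 011020 (2021).
\bibitem{MizM} K. Mizuta, Quantum \textbf{10}, 1974 (2026).
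\bibitem{Comp} P. Zeng, J. Sun, L. Jiang, and Q. Zhao, arXiv:2212.04566; X. Wang \emph{et al.}, arXiv:2607.11856.
\bibitem{MDK} K. Murota, J. W. Dai, and B. Koczor, arXiv:2611.37887.
\bibitem{LSTT} G. H. Low, Y. Su, Y. Tong, and M. C. Tran, PRX Quantum \textbf{4}, 020323 (2023).
\bibitem{DN} C. M. Dawson and M. A. Nielsen, Quantum Inf. Comput. \textbf{6}, 81 (2006).
\bibitem{VWC} F. Verstraete, M. M. Wolf, and J. I. Cirac, Nat. Phys. \textbf{5}, 633 (2009).
\bibitem{CGMSY} R. Cleve, D. Gottesman, M. Mosca, R. D. Somma, and D. Yonge-Mallo, \emph{Efficient discrete-time simulations of continuous-time quantum query algorithms}, STOC 2009.
\bibitem{Beals} R. Beals \emph{et al.}, Proc. R. Soc. A \textbf{469}, 20120686 (2013).
\bibitem{BCG} D. W. Berry, R. Cleve, and S. Gharibian, Quantum Inf. Comput. \textbf{14}, 1 (2014).
\bibitem{GSLW} G. H. Low and I. L. Chuang, Quantum \textbf{3}, 163 (2019); A. Gily\'en, Y. Su, G. H. Low, and N. Wiebe, \emph{Quantum singular value transformation and beyond}, STOC 2019.
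\bibitem{PQSV} D. Poulin, A. Qarry, R. Somma, and F. Verstraete, Phys. Rev. Lett. \textbf{106}, 170501 (2011).
\bibitem{CBC} L. Clinton, J. Bausch, and T. Cubitt, Nat. Commun. \textbf{12}, 4989 (2021).
\end{thebibliography}
\end{document}
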